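\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mC}{\mathsf{C}}
\newcommand{\mE}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}

\title{Almost every segment is the rotation set of a smooth torus diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Franks and Misiurewicz conjectured that a segment without rational points cannot be the rotation set of a homeomorphism of the two-torus, and Avila has announced a counterexample. We show that the conjecture fails for Lebesgue almost every segment, even in the smooth category: every segment on a line satisfying a subexponential Diophantine condition is the rotation set of a $C^\infty$ diffeomorphism. Each such segment is also an edge of a rotation set with infinitely many extreme points, again of a $C^\infty$ diffeomorphism. Some arithmetic condition is unavoidable, since a Baire generic segment is not the rotation set of any diffeomorphism.
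\end{abstract}

\section{Introduction}

The rotation set of a torus homeomorphism isotopic to the identity records the asymptotic velocities of its orbits. Misiurewicz and Ziemian~\cite{MZ1} proved that it is a compact convex subset of the plane, and a basic problem is to decide which such sets occur. Segments free of rational points are a particularly delicate feature of this problem. Boyland, de Carvalho and Hall~\cite{BCH1} met them in symbolic dynamics, as the \emph{exceptional} sets of letter frequencies on which a multi-dimensional continued fraction algorithm fails to converge. They later realised these as edges of rotation sets in a one-parameter family of homeomorphisms~\cite{BCH2}. A conjecture of Franks and Misiurewicz~\cite{FM} predicts that a segment without rational points is never the whole of a rotation set.

This paper shows that, from the point of view of measure, there is nothing exceptional about such segments, even for smooth maps. We describe the results informally, and then discuss earlier work and the method of proof.

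\bigskip
\noindent\textsc{Theorem~\ref{thm:segments}. (Segments)}\,\,
\emph{Every segment on a Diophantine line, and hence almost every segment in the plane, is the rotation set of a $C^\infty$ diffeomorphism.}

\bigskip
\noindent\textsc{Theorem~\ref{thm:edges}. (Edges)}\,\,
\emph{Every such segment is also an edge of a rotation set with interior of a $C^\infty$ diffeomorphism, whose extreme points accumulate on both ends of the edge.}

\bigskip
\noindent\textsc{Theorem~\ref{thm:obstruction}. (Obstructions)}\,\,
\emph{A Baire generic segment is not the rotation set of any $C^1$ diffeomorphism. For maps of the form used in Theorem~\ref{thm:segments}, superexponential rational approximation can already prevent realisation.}

\bigskip
For diffeomorphisms, then, the Franks--Misiurewicz conjecture is false for almost every segment and true for the generic one. The usual roles of arithmetic are reversed: the Diophantine lines carry the counterexamples, and the obstructions occur on Liouville lines.

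The conjecture excludes three kinds of segment. Those of irrational slope with a rational interior point were ruled out by Le Calvez and Tal~\cite{LT}. Those of rational slope without rational points are studied in~\cite{Kw3,KPS,Ko,PS}. The third kind, of irrational slope and without rational points, includes almost all segments. Here Avila has presented a smooth minimal counterexample. It is unpublished, and we know it only from the reports in~\cite{LT,PS}. We know of no published result which realises a prescribed segment of this kind by a diffeomorphism. As for rotation sets with interior, Kwapisz realised every rational polygon by a $C^\infty$ diffeomorphism~\cite{Kw1} and gave the first non-polygonal example~\cite{Kw2}, of class $C^1$. As far as we know, Theorem~\ref{thm:edges} gives the first non-polygonal examples of class $C^\infty$.

Our diffeomorphisms come from a family of scalar equations $\dot x=g(x,t,h)$, each quasi-periodic in $(x,t)$. If $g$ were periodic in $x$, the theorem of Herman~\cite{He} would force a single rotation number. We construct instead a sparse network of pieces of solutions, with slopes close to $1$ and $-1$, in which a tiny push at each crossing decides which piece continues into which. A much sparser network is then routed through the first, and so on. The routes contract before each crossing and expand after it. The pushes needed are therefore almost exponentially small in the scale of the network, which pays for localising them in $h$. The idea of playing exponential smallness against the cost of localisation is familiar from the work of Young~\cite{Yo} and of Wang and You~\cite{WY} on quasi-periodic linear cocycles.

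Section~\ref{sec:defs} gives precise statements and reduces the problem to a scalar equation. Section~\ref{sec:prelim} describes the geometry of the networks, and Section~\ref{sec:networks} constructs them. Theorem~\ref{thm:segments} is proved in Section~\ref{sec:proof}, and Theorems~\ref{thm:edges} and~\ref{thm:obstruction} in Sections~\ref{sec:edges} and~\ref{sec:obstruction}.

\section{Definitions and statement of results}
\label{sec:defs}

By a \emph{lift} we mean a lift $F\colon\R^2\to\R^2$ of a homeomorphism of $\T^2=\R^2/\Z^2$ isotopic to the identity. Its rotation set $\rho(F)$ is the set of limits of sequences $(F^{N_i}(z_i)-z_i)/N_i$ with $z_i\in\R^2$ and $N_i\to\infty$. Segments are compact and are not points. We use the following known results.
\begin{enumerate}[(R1)]
\item $\rho(F)$ is compact and convex, and is the set of means of $F-\mathrm{id}$ with respect to invariant probability measures on $\T^2$. Each extreme point is $\lim (F^N(z)-z)/N$ for some $z$ \cite{MZ1}.
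\item In the uniform topology, $\rho$ is upper semi-continuous~\cite{MZ1}, and it is continuous at every $F$ for which $\rho(F)$ has interior~\cite{MZ2}.
\item The boundary of $\rho(F)$ in $\R^2$ contains no segment of irrational slope with a rational point in its relative interior \cite[Theorem~C]{LT}.
\item If $\rho(F)$ has interior, then the distance from $F^N(z)-z$ to $N\rho(F)$ is bounded, uniformly in $z\in\R^2$ and $N\ge1$ \cite[Theorem~D]{LT}.
\end{enumerate}

Write $L(\alpha,\beta)$ for the line $z_2=\alpha z_1+\beta$, and $\|y\|$ for the distance from $y\in\R$ to $\Z$. The line is \emph{subexponential} if there are $c>0$ and $\kappa\in(0,1)$ such that
\begin{equation}
\label{eq:dio}
\|p\alpha+q\beta\|\ge c\exp\big(-\max(|p|,|q|)^\kappa\big)\qquad\text{for all }(p,q)\in\Z^2\setminus\{0\}.
\end{equation}
This is weaker than the usual Diophantine condition. It therefore holds for almost every $(\alpha,\beta)$, and whenever $1,\alpha,\beta$ are algebraic and rationally independent. A lift $F$ is a \emph{shear along} a line $L$ if $F(z)-z\in L$ for all $z$.

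\begin{theorem}
\label{thm:segments}
Let $S$ be a segment on a subexponential line $L$. Then $S=\rho(F)$ for some lift $F$ of a $C^\infty$ diffeomorphism, which can be taken to be a shear along $L$.
\end{theorem}

For example, the segment from $(0,\sqrt3)$ to $(1,\sqrt2+\sqrt3)$ is the rotation set of a $C^\infty$ diffeomorphism.

\begin{theorem}
\label{thm:edges}
Let $S$ and $L$ be as in Theorem~\ref{thm:segments}. There is a lift $G$ of a $C^\infty$ diffeomorphism such that $\rho(G)$ has interior, $L$ supports $\rho(G)$, and $\rho(G)\cap L=S$. Each endpoint of $S$ has $L$ as its only supporting line, and is a limit of other extreme points of $\rho(G)$.
\end{theorem}

\begin{theorem}\mbox{}
\label{thm:obstruction}
\begin{enumerate}[a)]
\item For a residual set of $(\alpha,\beta)\in\R^2$, no segment on $L(\alpha,\beta)$ is the rotation set of a bi-Lipschitz lift.
\item If $\liminf_{q\to\infty}q^{-1}\log\|q\alpha\|=-\infty$ and $\beta$ is Diophantine, then the rotation set of every Lipschitz shear along $L(\alpha,\beta)$ is a point.
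\end{enumerate}
\end{theorem}

Until the end of Section~\ref{sec:edges}, fix a segment $S=[v-w,v+w]$ on a subexponential line $L=L(\alpha,\beta)$. Introduce linear coordinates $(x,t,h)$ on space-time $\{(z,t)\}=\R^2\times\R$ by
\[
z=tv+xw+(0,h).
\]
We call $h=z_2-\alpha z_1-\beta t$ the \emph{height}. Let $\Gamma$ be the lattice $\Z^3$ written in these coordinates. Unless heights are mentioned, \emph{distances and intersections refer to projections to the $(x,t)$-plane}, with the maximum norm $|\cdot|$. After increasing $\kappa<1$ and decreasing $c$, condition~\eqref{eq:dio} gives
\begin{equation}
\label{eq:lattice}
|h(\gamma)|\ge c\exp(-|\gamma|^\kappa)\qquad\text{for all }\gamma\in\Gamma\setminus\{0\}.
\end{equation}

If $g\colon\R^3\to\R$ is smooth and $\Gamma$-periodic, then the equation $\dot z=v+gw$ is periodic in space and time. Its time-one map $F$ is a shear along $L$ and lifts a $C^\infty$ diffeomorphism. In the new coordinates $h$ is constant along solutions, and the equation reads
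\begin{equation}
\label{eq:ode}
\dot x=g(x,t,h).
\end{equation}
For the solution through $z$ at an integer time $t_0$ we have
\begin{equation}
\label{eq:disp}
F^N(z)-z=Nv+\big(x(t_0+N)-x(t_0)\big)w.
\end{equation}
Theorems~\ref{thm:segments} and~\ref{thm:edges} will be deduced from the following result.

\begin{theorem}
\label{thm:ode}
There are a $\Gamma$-periodic $C^\infty$ function $g$ and a $\Gamma$-invariant set $Z\subset\R^3$ with the following properties.
\begin{enumerate}[a)]
\item $\limsup_{T\to\infty}\,\sup|x(t+T)-x(t)|/T\le1$, the supremum being over all $t$ and all solutions of~\eqref{eq:ode}, at all heights.
\item For each choice of sign there are solutions $x_i$, on intervals $[t_i,t_i']$ and at heights $h_i$, whose graphs lie in $Z$ and which satisfy $\pm(x_i(t_i')-x_i(t_i))-(t_i'-t_i)\to\infty$.
\item $Z\cap\{t=0\}$ is a locally finite union of disjoint compact rectangles, with sides parallel to the $x$- and $h$-axes.
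\end{enumerate}
\end{theorem}

\section{Preliminaries}
\label{sec:prelim}

Fix $\lambda\in(\kappa,1)$, and set
\begin{gather*}
s_n=1+1/n,\qquad B_n=2^{n^2},\qquad R_n=2^{n^4},\qquad D_n=B_nR_n,\\
\delta_n=\exp(-R_n^\lambda),\qquad \eps_n=\exp(-R_n/B_n).
\end{gather*}
The $n$th network will have slopes $\pm s_n$, spacing at least $R_n$, and thickness about $\delta_n$ in the $h$-direction. We have $\delta_{n+1}=o(\delta_n)$ and, for every fixed $k$,
\begin{equation}
\label{eq:scales}
n^k=o(B_{n+1}/B_n),\qquad B_{n+1}^k=o(R_{n+1}/R_n),\qquad \sum_n\eps_{n-1}\delta_{n+1}^{-k}<\infty.
\end{equation}
\emph{In this section and the next we assume that $n\ge n_0$, where $n_0$ is sufficiently large in terms of $c$, $\kappa$ and $\lambda$.}

A \emph{rod} $\sigma$ is a segment in a plane $\{h=h_\sigma\}$ on which $t$ is not constant. Its \emph{slope} is $dx/dt$, and its \emph{duration} is the length of its projection to the $t$-axis. Each rod will carry a \emph{mark}, either $\mC$ (contracting) or $\mE$ (expanding).

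\begin{lemma}
\label{lem:rods}
Let $|s|\le2$ and $0<R\le R_n$. There is a $\Gamma$-invariant family of marked rods of slope $s$ and duration $n^{16}R$, finite modulo $\Gamma$, such that:
\begin{enumerate}[a)]
\item distinct rods whose heights differ by at most $20\delta_n$ are at distance at least $R$; and
\item for every $(x,t,h)$ and either mark, some rod with that mark has height within $\delta_n$ of $h$ and midpoint within $n^{11}R$ of $(x,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:lattice}, every non-zero $\gamma\in\Gamma$ with $|\gamma|\le n^{17}R_n$ has $|h(\gamma)|>20\delta_n$. In particular, a rod and its own translates cannot violate~a).

Put $K=n^{11}R/2$. Let $P\subset\R^3$ be maximal among the $\Gamma$-invariant sets which are $1$-separated for the norm $\max(|x|/K,|t|/K,|h|/\delta_n)$. It is finite modulo $\Gamma$ and $1$-dense. For each orbit $p+\Gamma\subset P$ and each mark in turn, place a rod with midpoint $p+(\xi,0,0)$, where $|\xi|\le K$, together with its translates. Any choice of the numbers $\xi$ gives~b).

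A previously placed rod can conflict with the new one only if its point of $P$ is within $O(n^{16}R)$ of $p$, and within $20\delta_n$ in height. There are $O(n^{10})$ such rods, and each excludes an interval of $\xi$ of length at most $6R$. Since $2K=n^{11}R$, some $\xi$ remains.
\end{proof}

A \emph{grid of level $n$} is the union of two such families, with $R=R_n$ and slopes $s_n$ and $-s_n$. Two of its rods (possibly equal) are \emph{linked} if their heights differ by at most $6\delta_n$. A \emph{node} is a pair of linked rods of opposite slopes which intersect. We think of it as lying on both rods, at their intersection. An \emph{edge} is the part of a rod between two consecutive nodes. It is directed by increasing $t$, and inherits the height and the mark of the rod. A \emph{route} is a finite sequence of edges, each starting at the node where the previous one ends.

Each rod has a \emph{range} $J_\sigma=[h_\sigma-2\delta_n,h_\sigma+2\delta_n]$. For an edge $e$ on $\sigma$ put $J_e=J_\sigma$, and for a node $\nu=\{\sigma,\sigma'\}$ put $J_\nu=J_\sigma\cup J_{\sigma'}$.

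\begin{lemma}
\label{lem:separation}
Let $X$ and $Y$ be distinct nodes or edges which lie on linked rods. Then they are at distance at least $R_n$, unless one is an endpoint of the other or they are edges with a common endpoint. In particular, every edge has duration at least $R_n/2$.
\end{lemma}

\begin{proof}
The heights of all the rods involved differ by at most $18\delta_n$, so Lemma~\ref{lem:rods}\,a) applies to any two of them which are parallel. This settles the case of two nodes.

Let $X$ be a node and $Y$ an edge. Either the rod of $X$ parallel to $Y$ differs from the rod of $Y$, and we are done, or the nearest point of $Y$ to $X$ is a node, and the first case applies.

Finally, two edges on linked rods which intersect have a common endpoint. If they are disjoint, the distance between them is attained at an endpoint of one of them, and the second case applies.
\end{proof}

We shall need to approximate polygonal paths by routes. Put $U=n^{12}R_n$. A \emph{leg} is a segment in the $(x,t)$-plane with slope $\pm s_n$ and duration in $[U,n^3U]$. A \emph{zigzag} is a path, with $t$ increasing, made of legs of alternating slopes. A rod \emph{fits} a leg if it contains a translate, by a vector of norm at most $n^{11}R_n$, of the leg prolonged by time $U$ at each end.

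\begin{lemma}
\label{lem:legs}
Fix a grid of level $n$.
\begin{enumerate}[a)]
\item Given a leg, a mark and a height $h$, there is a rod with that mark and with height within $\delta_n$ of $h$ which fits the leg, and which also fits every collinear leg meeting it.
\item If two linked rods fit legs of opposite slopes with a common endpoint, then they form a node within $U/10$ of that endpoint.
\item If a rod fits a leg and has nodes within $U/10$ of both its endpoints, then there are between $1$ and $n^{16}$ edges between these nodes, all within $U/10$ of the leg.
\end{enumerate}
\end{lemma}

\begin{proof}
For~a), apply Lemma~\ref{lem:rods}\,b) at the midpoint of the leg, noting that rods have duration $n^4U$. In~b) the two translated lines cross within $O(U/n)$ of the common endpoint. Part~c) holds because the nodes are separated by a time between $U/2$ and $2n^{15}R_n$, and edges have duration at least $R_n/2$.
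\end{proof}

\section{Networks}
\label{sec:networks}

Fix a smooth function $\psi\colon\R\to[0,1]$ which equals $1$ on $[-1,1]$ and is supported in $(-3/2,3/2)$. Fix also a smooth $\psi_0\ge0$, supported in $(0,1)$, with integral $1$.

A \emph{gate} is a rectangle $Q=[x_0-2,x_0+2]\times[t_0,t_0+1]$. Its \emph{entrance} and \emph{exit} are the parts of the sides $t=t_0$ and $t=t_0+1$ on which $|x-x_0|\le1$. Its \emph{bump} is the function $\psi(x-x_0)\psi_0(t-t_0)$. Suppose that, at some height, $g$ equals $u$ times the bump on $Q$. Then the solution from a point $x$ of the entrance arrives at $x+u$, provided that this point lies in the exit.

A \emph{tube} is a set
\[
T=\{(x,t):t^-\le t\le t^+,\ |x-c(t)|\le r(t)\},
\]
where $c$ and $r>0$ are continuous. We write $c^\pm=c(t^\pm)$ and $r^\pm=r(t^\pm)$. It is a \emph{$g$-tube over} $J\subset\R$ if $c+\xi r$ solves~\eqref{eq:ode} for all $\xi\in[-1,1]$ and $h\in J$. Thus the flow along a $g$-tube is affine and does not depend on the height.

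\begin{defn}
Let $g$ be smooth and $\Gamma$-periodic. A \emph{network of level $n$ for $g$} is a grid of level $n$, together with a $\Gamma$-equivariant choice of a gate $Q_\nu$ (with bump $\psi_\nu$) and a number $u_\nu$ for each node, and of a tube $T_e$ for each edge, satisfying the following conditions.
\begin{enumerate}[(N1)]
\item $g=u_\nu\psi_\nu$ on $Q_\nu\times J_\nu$. If $e$ runs from $\nu$ to $\nu'$, then $T_e$ is a $g$-tube over $J_e$ which starts in the exit of $Q_\nu$ and ends in the entrance of $Q_{\nu'}$.
\item $Q_\nu$ and $T_e$ lie within $R_n/n^2$ of $\nu$ and $e$ respectively.
\item $r_e^\pm\ge\exp(-D_n)$ for every $e$. If $e$ is marked $\mC$ then $r_e^-\ge\eps_n$ and $r_e^+\le\eps_n^2$. If $e$ is marked $\mE$ then $r_e^-\le\eps_n^2$ and $r_e^+\ge\eps_n$.
\item If $e$ ends at $\nu$ and $e'$ starts at $\nu$, then $|c_{e'}^--c_e^+-u_\nu|\le\eps_{n-1}$.
\item If both rods of $\nu$ are marked $\mC$, then $|c_{e_1}^+-c_{e_2}^+|\le r_e^-/2$ whenever $e_1,e_2$ end at $\nu$ and $e$ starts at $\nu$. If both are marked $\mE$, then $|c_{e_1}^--c_{e_2}^-|\le r_e^+/2$ whenever $e_1,e_2$ start at $\nu$ and $e$ ends at $\nu$.
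\end{enumerate}
The \emph{carrier} of the network is the union of the sets $Q_\nu\times J_\nu$ and $T_e\times J_e$.
\end{defn}

Condition (N4) says that any incoming tube can be aimed at any outgoing one by a tiny change in $g$. Condition (N5) allows two solutions to be merged into a single contracting tube, or split from a single expanding one. Note that $r_e^\pm\le1$ by (N1).

An \emph{adjustment} of the network is a $\Gamma$-periodic function $\sum_\nu\psi_\nu(x,t)\phi_\nu(h)$, where each $\phi_\nu$ is smooth and vanishes outside $J_\nu$. By Lemma~\ref{lem:separation} and (N2), distinct nodes whose ranges meet have disjoint gates. Moreover $\psi_\nu$ vanishes on $T_e$ whenever $J_\nu$ meets $J_e$: either $\nu$ is far from $e$, or it is an endpoint of $e$ and $\psi_\nu$ vanishes throughout the time interval of $T_e$. Hence \emph{adding an adjustment to $g$ does not change it on any $T_e\times J_e$, and changes the translation across $Q_\nu$ at a height $h\in J_\nu$ from $u_\nu$ to $u_\nu+\phi_\nu(h)$.}

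\begin{lemma}
\label{lem:start}
Some smooth $\Gamma$-periodic function has a network of level $n$ whose carrier satisfies condition~c) of Theorem~\ref{thm:ode}.
\end{lemma}

\begin{proof}
Take any grid of level $n$. Give the node $\nu$ at $(x_\nu,t_\nu)$ the gate with $(x_0,t_0)=(x_\nu,t_\nu)$, and put $u_\nu=0$. Let $a_\nu=3\eps_n^2$ if both rods of $\nu$ are marked $\mC$, and $a_\nu=3\eps_n$ otherwise. Define $b_\nu$ in the same way using the mark $\mE$.

For an edge $e$ of slope $\pm s_n$ from $\nu$ to $\nu'$, put
\[
t^-=t_\nu+1,\qquad t^+=t_{\nu'},\qquad c^-=x_\nu\pm b_\nu,\qquad c^+=x_{\nu'}\mp a_{\nu'}.
\]
Let $(r^-,r^+)$ be $(\eps_n,\eps_n^2)$ if $e$ is marked $\mC$, and $(\eps_n^2,\eps_n)$ if it is marked $\mE$. Define $(c_e,r_e)=(1-\theta)(c^-,r^-)+\theta(c^+,r^+)$, where $\theta\colon[t^-,t^+]\to[0,1]$ is smooth, equals $0$ near $t^-$ and $1$ near $t^+$, and is within $1/(t^+-t^-)$ of the affine bijection. Then (N2)--(N5) are immediate.

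The widened tube $|x-c_e|\le2r_e$ stays within $O(1)$ of $e$, and lies strictly between the lines $x=x_\nu$ and $x=x_{\nu'}$. With Lemma~\ref{lem:separation}, this shows that distinct edges on linked rods have disjoint widened tubes. Put
\[
g(x,t,h)=\sum_e\psi\Big(\frac{h-h_e}{2\delta_n}\Big)\,\psi\Big(\frac{x-c_e(t)}{r_e(t)}\Big)\Big(\dot c_e(t)+\frac{x-c_e(t)}{r_e(t)}\,\dot r_e(t)\Big),
\]
each term being extended smoothly by zero outside its time interval. Only the term indexed by $e$ can be non-zero on $T_e\times J_e$, and every term vanishes on $Q_\nu\times J_\nu$. This gives (N1).

The slice $t=0$ of the carrier is a locally finite union of rectangles. Slices of different gates or tubes are disjoint, except that the end of a tube is contained in the adjoining gate. This gives condition~c).
\end{proof}

The next lemma is the main step. Put $W=B_n^4R_n$, so that $n^kW=o(R_{n+1})$ for every fixed $k$.

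\begin{lemma}
\label{lem:refine}
Suppose that $g$ has a network of level $n$ (the \emph{old} network). Then there are an adjustment $g'-g$ of it and a network of level $n+1$ for $g'$ (the \emph{new} network) with the following properties.
\begin{enumerate}[a)]
\item $\|g'-g\|_{C^k}\le A_k\,\eps_{n-1}\delta_{n+1}^{-k}$ for each $k$, where $A_k$ depends only on $k$.
\item Every new node $\mu$ has $Q_\mu=Q_\nu$ and $J_\mu\subset J_\nu$ for some old node $\nu$. The new carrier is contained in the old one.
\item Let $g''$ be a bounded smooth function which agrees with $g'$ outside the sets $Q_\mu\times J_\mu$ of the new network. Suppose that $(x_0,t_0)$ is further than $n^{17}W$ from every new rod whose height is within $7\delta_{n+1}$ of $h$. Then the solution for $g''$ at height $h$ through $(x_0,t_0)$ satisfies
\[
|x(t_0+n^{15}W)-x_0|\le n^{15}W.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
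Choose any grid of level $n+1$. We write $\mu$ and $\eta$ for its nodes and edges, and keep $\nu$ and $e$ for old ones. Each choice below is made for one object in each $\Gamma$-orbit and extended equivariantly.

\medskip\noindent\emph{Step 1: routes.} We associate old routes to three kinds of object.

\smallskip
\emph{New nodes.} Let $\mu$ be a new node at the point $p$, and let $h_\mu$ be the height of its rod of positive slope. Define even integers
\[
(j_\mu,l_\mu)=\begin{cases}(B_n^3,\,2)&\text{if both rods of $\mu$ are marked $\mC$,}\\ (2,\,B_n^3)&\text{otherwise.}\end{cases}
\]
Draw a zigzag with legs of duration $U$ from $p_\mu^-=p-(0,j_\mu U)$ through $p$ to $p_\mu^+=p+(0,l_\mu U)$, and add one more such leg at each end. Mark the legs before $p$ with $\mC$ and those after $p$ with $\mE$. Choose old rods for the legs by Lemma~\ref{lem:legs}\,a), using the height $h_\mu$.

We obtain a route $P_\mu$ from a \emph{merge node} near $p_\mu^-$, through a \emph{middle node} near $p$, to a \emph{split node} near $p_\mu^+$. Both rods of the merge node are marked $\mC$, and both rods of the split node are marked $\mE$. Before the middle node there are between $j_\mu$ and $n^{16}j_\mu$ edges, all marked $\mC$. After it there are between $l_\mu$ and $n^{16}l_\mu$ edges, all marked $\mE$.

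\smallskip
\emph{New edges.} Let $\eta$ run from $\mu$ to $\mu'$, and suppose that it has slope $s_{n+1}$ (the other case is the mirror image). The chord from $p_\mu^+$ to $p_{\mu'}^-$ has duration at least $R_{n+1}/3$ and slope $s=s_{n+1}+O(W/R_{n+1})$. A zigzag with the same endpoints must spend times $\tau_+$ and $\tau_-$ on legs of positive and negative slope, where
\[
\frac{\tau_+}{\tau_-}=\frac{s_n+s}{s_n-s}=(2+o(1))\,n^2.
\]
Put $m=\lfloor\tau_-/U\rfloor$. The \emph{bridge} of $\eta$ is the zigzag from $p_\mu^+$ to $p_{\mu'}^-$ with $m+1$ equal legs of positive slope and $m$ equal legs of negative slope. Their durations lie in $[n^2U,n^3U]$ and $[U,2U]$ respectively. The bridge stays within $O(n^3U)$ of the chord, and has at least $R_{n+1}/(3n^{15}R_n)$ legs.

For the first leg of the bridge, use the parallel rod of the split node of $\mu$. For the last leg, use the parallel rod of the merge node of $\mu'$. These rods fit by Lemma~\ref{lem:legs}\,a). For the other legs choose rods by the same lemma, using the mark and height of $\eta$. We obtain a route $P_\eta$ from the split node of $\mu$ to the merge node of $\mu'$. It consists of a non-empty string of $\mE$-edges followed by a non-empty string of $\mC$-edges.

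\smallskip
\emph{Guides.} Apply Lemma~\ref{lem:rods} with $n+1$ in place of $n$, $s=0$ and $R=W$. Discard each of the resulting rods which comes within $3W$ of a rod of the new grid whose height is within $6\delta_{n+1}$ of its own. Call the remaining ones \emph{guides}. Along each guide $\zeta$ draw a zigzag with legs of duration $U$, which starts at the beginning of $\zeta$ and stops within time $U$ of its end. Choose old rods by Lemma~\ref{lem:legs}\,a), using the height $h_\zeta$. We obtain a route $P_\zeta$ between the nodes near the first and last corners.

\smallskip
For a new rod, new edge or guide $X$ put $\chi_X(h)=\psi\big((h-h_X)/(2\delta_{n+1})\big)$. For a new node $\mu=\{\sigma,\sigma'\}$ put $\chi_\mu=1-(1-\chi_\sigma)(1-\chi_{\sigma'})$. Thus $\chi_\eta=1$ on $J_\eta$ and $\chi_\mu=1$ on $J_\mu$.

From now on $X$ and $Y$ denote new nodes, new edges or guides. Since $9\delta_{n+1}\le\delta_n$, the range of every old rod chosen for $X$ contains the support of $\chi_X$. In particular these rods are linked, as Lemma~\ref{lem:legs}\,b) required. The route $P_X$, with its tubes and gates, lies within $W/10$ of $X$.

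\medskip\noindent\emph{Step 2: the routes do not interfere.} Say that a new node \emph{owns} all the nodes of its route, and that a new edge or guide owns the nodes of its route other than the two ends. We claim that if $X\ne Y$ and the supports of $\chi_X$ and $\chi_Y$ meet, then no old node is owned by both.

Such $X$ and $Y$ lie on rods whose heights differ by at most $6\delta_{n+1}$. If either is a guide, they are therefore at distance at least $W$, and the claim holds. Otherwise Lemma~\ref{lem:separation} leaves only the incident cases. A node $\mu$ and an edge incident with it own old nodes at different times, and so do an edge ending at $\mu$ and an edge starting at $\mu$.

Suppose that $X$ and $Y$ both end at $\mu$, and write $p_\mu^-=(x_*,t_*)$. By the bounds on the durations of the legs, one bridge lies in the region $x_*-x\ge(t_*-t)/2$ and the other in the region $x-x_*\ge(t_*-t)/2$. An old node on both routes is within $U$ of both bridges, so its time is within $3U$ of $t_*$. It therefore lies on the rods chosen for the two last legs. Hence it is the merge node, which neither $X$ nor $Y$ owns. Two edges starting at $\mu$ are treated in the same way.

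\medskip\noindent\emph{Step 3: the adjustment.} Let $X$ own $\nu$, and let $e$ and $e'$ be the edges of $P_X$ which end and start at $\nu$. At the merge node of $X=\mu$, take for $e$ the last edge of $P_\eta$, for one new edge $\eta$ ending at $\mu$. At the split node, take for $e'$ the first edge of $P_\eta$, for one $\eta$ starting at $\mu$. Put
\[
a_{X,\nu}=c_{e'}^--c_e^+-u_\nu,
\]
or $a_{X,\nu}=0$ if the required $\eta$ does not exist, and define
\[
g'=g+\sum_X\ \sum_{\nu\text{ owned by }X}a_{X,\nu}\,\psi_\nu(x,t)\,\chi_X(h).
\]
The sum is an adjustment, and by Step~2 its terms have disjoint supports. Property~a) follows from (N4). At every height where $\chi_X=1$, the gate $Q_\nu$ now translates by $c_{e'}^--c_e^+$, and so carries the centre of $T_e$ to the centre of $T_{e'}$.

\medskip\noindent\emph{Step 4: the new gates and tubes.} If $\nu$ is the middle node of $\mu$, put $Q_\mu=Q_\nu$ and $u_\mu=u_\nu+a_{\mu,\nu}$. Then $g'=u_\mu\psi_\mu$ on $Q_\mu\times J_\mu$.

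Let $\eta$ run from $\mu$ to $\mu'$. Concatenate the part of $P_\mu$ after its middle node, the route $P_\eta$, and the part of $P_{\mu'}$ before its middle node. The result is a route $e_1\dots e_{a+b}$ made of $a$ edges marked $\mE$ followed by $b$ edges marked $\mC$, in which $e_a$ and $e_{a+1}$ belong to $P_\eta$. On $J_\eta$ we have $\chi_\mu=\chi_\eta=\chi_{\mu'}=1$.

At a height in $J_\eta$, take the interval of radius $\eps_n$ about the centre at the end of $T_{e_a}$. By (N3) it lies in that tube, and the next gate carries it into $T_{e_{a+1}}$. Follow it forwards. On leaving a $\mC$-edge $e_i$ it is within $\eps_n^2$ of the centre. It therefore enters $T_{e_{i+1}}$ within $\eps_n^2\le r_{e_{i+1}}^-/2$ of the centre, apart from a possible further shift at the merge node, which is at most $r_{e_{i+1}}^-/2$ by (N5). So the interval stays in the tubes and gates of the route until it reaches the entrance of $Q_{\mu'}$. The same argument, with time reversed and the second half of (N5), follows it backwards to the exit of $Q_\mu$.

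The motion is affine and independent of $h\in J_\eta$, so the interval sweeps out a $g'$-tube $T_\eta$ over $J_\eta$. This gives (N1) and (N2) at level $n+1$, and also property~b).

Each $\mC$-edge followed forwards, and each $\mE$-edge followed backwards, multiplies lengths by a factor in $[\exp(-D_n),\eps_n]$. Hence
\begin{equation}
\label{eq:radii}
\exp(-(a+1)D_n)\le r_\eta^-\le\eps_n^{\,a},\qquad \exp(-(b+1)D_n)\le r_\eta^+\le\eps_n^{\,b}.
\end{equation}

\medskip\noindent\emph{Step 5: conditions (N3)--(N5).} Old edges have duration at least $R_n/2$, so $a+b+1\le n^{17}R_{n+1}/R_n$. By~\eqref{eq:radii} and~\eqref{eq:scales},
\[
r_\eta^\pm\ge\exp(-n^{17}B_nR_{n+1})\ge\exp(-D_{n+1}).
\]
If $\eta$ is marked $\mC$, then the only leg of its bridge with an $\mE$-rod is the first. Thus $a+1\le n^{17}l_\mu$ and $b\ge R_{n+1}/(n^{16}R_n)$, and so
\begin{equation}
\label{eq:Cedge}
r_\eta^-\ge\exp(-n^{17}l_\mu D_n)\ge\eps_{n+1},\qquad
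r_\eta^+\le\exp\Big(-\frac{R_{n+1}}{n^{16}B_n}\Big)\le\eps_{n+1}^2.
\end{equation}
If $\eta$ is marked $\mE$, the same estimates hold with $r_\eta^-$ and $r_\eta^+$ exchanged and with $j_{\mu'}$ in place of $l_\mu$. This proves (N3).

Let $e$ and $e'$ be the edges of $P_\mu$ just before and after the middle node, so that $u_\mu=c_{e'}^--c_e^+$. New tubes which end at $\mu$ end inside $T_e$, and those which start at $\mu$ start inside $T_{e'}$. The discrepancy in (N4) is therefore at most $r_e^++r_{e'}^-\le2\eps_n^2\le\eps_n$, as required.

Suppose that both rods of $\mu$ are marked $\mC$, so that $j_\mu=B_n^3$ and $l_\mu=2$. Two new tubes ending at $\mu$ both enter the first tube of $P_\mu$. They are then moved by the same affine maps through at least $B_n^3$ contracting edges. Their final centres therefore differ by at most
\[
2\eps_n^{B_n^3}=2\exp(-B_nD_n)\le\tfrac12\exp(-2n^{17}D_n).
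\]
By~\eqref{eq:Cedge}, this is at most $r_\eta^-/2$ for each $\eta$ starting at $\mu$. If both rods are marked $\mE$, then $j_\mu=2$ and $l_\mu=B_n^3$, and the same argument applies with time reversed. This proves (N5).

\medskip\noindent\emph{Step 6: property~c).} Let $\zeta$ be a guide and let $|h-h_\zeta|\le\delta_{n+1}$. By Step~3, the centres of the tubes of $P_\zeta$ join up to form a solution for $g'$ at height $h$. It stays within $W/10$ of $\zeta$, and is defined throughout the time interval of $\zeta$ except for at most $W$ at each end. Because of the rods which were discarded, it avoids every $Q_\mu\times J_\mu$. It is therefore also a solution for $g''$.

Now let $(x_0,t_0)$ and $h$ be as in~c). The family from which the guides were selected contains rods with heights within $\delta_{n+1}$ of $h$ and midpoints within $(n+1)^{11}W$ of the two points $(x_0\pm n^{12}W,t_0)$. They lie within $(n+1)^{16}W$ of $(x_0,t_0)$, so by hypothesis they were not discarded. They provide two solutions on $[t_0,t_0+n^{15}W]$ which start on opposite sides of $x_0$ and stay within $2n^{12}W$ of it. Solutions at the same height cannot cross, and c) follows.
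\end{proof}

\section{Proof of Theorem~\ref{thm:segments}: $\rho(F)=S$}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:ode}]
Let $g_{n_0}$ be given by Lemma~\ref{lem:start}, and let $Z$ be the carrier of its network, so that~c) holds. Lemma~\ref{lem:refine} produces functions $g_n$ with networks of level $n$ for all $n\ge n_0$. By Lemma~\ref{lem:refine}\,a) and~\eqref{eq:scales}, they converge in every $C^k$ norm to a smooth $\Gamma$-periodic function $g$.

By Lemma~\ref{lem:refine}\,b), all the carriers lie in $Z$, and an adjustment of one network is an adjustment of every earlier network. Hence $g=g_n$ on the sets $T_e\times J_e$ of level $n$, and also outside the sets $Q_\nu\times J_\nu$ of level $n$.

To prove~b), take an edge of level $n$ and slope $\pm s_n$; such edges exist by Lemma~\ref{lem:legs}. The centre of its tube is a solution for $g$ with graph in $Z$. By Lemma~\ref{lem:separation} and (N2), its duration $\tau$ is at least $R_n/3$, and
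\[
\pm(c^+-c^-)-\tau\ \ge\ (s_n-1)\tau-\frac{6R_n}{n^2}\ \ge\ \frac{R_n}{3n}-\frac{6R_n}{n^2}\ \longrightarrow\ \infty.
\]

To prove~a), let $M=\sup|g|$, let $n$ be large, and put $W=B_n^4R_n$ and $T=n^{15}W$. Consider a solution at height $h$ at the times $t_i=t_0+iT$, for $0\le i\le n^3$. Call a rod of level $n+1$ \emph{close at time $t_i$} if its height is within $7\delta_{n+1}$ of $h$ and it is within $n^{17}W$ of $(x(t_i),t_i)$. This piece of the solution has diameter $o(R_{n+1})$. By Lemma~\ref{lem:rods}\,a), at most one rod of each slope is ever close.

Proceed from $t_0$ as follows. If no rod is close at $t_i$, move to $t_{i+1}$: by Lemma~\ref{lem:refine}\,c) with $g''=g$, the value of $x$ changes by at most $T$. If a rod is close at $t_i$, move to the last time $t_j$ at which that rod is close, and then to $t_{j+1}$ if $j<n^3$. In this case $x$ changes by at most $s_{n+1}(t_j-t_i)+6n^{17}W+MT$. The second case arises at most twice, so
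\[
|x(t_0+n^3T)-x(t_0)|\le s_{n+1}n^3T+12n^2T+2MT=\big(1+O(1/n)\big)\,n^3T.
\]
The estimate is uniform in the solution and in $t_0$. Subdividing long time intervals, and then letting $n\to\infty$, gives~a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:segments}]
Let $F$ be the time-one map associated with the function $g$ of Theorem~\ref{thm:ode}. By~\eqref{eq:disp} and part~a) of that theorem, $\rho(F)\subset S$. Since $g$ is bounded, the intervals in part~b) have lengths tending to infinity, and can be trimmed so as to have integer endpoints. By~a) and~b), the mean slopes of these solutions tend to $\pm1$. Hence $v\pm w\in\rho(F)$, and $\rho(F)=S$ by convexity.
\end{proof}

It follows that smooth scalar equations with three Diophantine frequencies need not have rotation numbers at all.

\begin{corollary}
Let $g$ be as in Theorem~\ref{thm:ode}. For a residual set of heights $h$, every solution of~\eqref{eq:ode} satisfies $\limsup_{t\to\infty}x(t)/t=1$ and $\liminf_{t\to\infty}x(t)/t=-1$.
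\end{corollary}

\begin{proof}
By (R1) some solution has $x(t)/t\to1$. Let $K\ge1$ be an integer. Since $\alpha$ is irrational, the translates of this solution by $\Gamma\cap\{t=0\}$ which satisfy $x(0)<-K$ have a dense set of heights. Solutions at the same height do not cross. So, for an open dense set of $h$, the solution with $x(0)=-K$ satisfies $x(t)>(1-1/K)t$ for some $t>K$, as do all solutions to its right. Intersect these sets over $K$, and argue symmetrically for the lower limit.
\end{proof}

\section{Rotation sets with interior}
\label{sec:edges}

The orbits which realise the endpoints of $S$ are confined to $Z$. We can therefore modify the map elsewhere so as to enlarge its rotation set on one side of $L$.

\begin{proof}[Proof of Theorem~\ref{thm:edges}]
Let $F$ be as above. Identify $\R^2$ with the plane $t=0$, so that $h(z)=z_2-\alpha z_1$ and $h(F(z)-z)=\beta$. Let $Z_0=Z\cap\{t=0\}$ and $\Omega=\R^2\setminus Z_0$. Both sets are $\Z^2$-invariant, and the orbit segments of $F$ given by Theorem~\ref{thm:ode}\,b) lie in $Z_0$. By Theorem~\ref{thm:ode}\,c), $\Omega$ is open, connected and unbounded, while the components of $Z_0$ are bounded. So there is some $z_*\in\Omega$ with $F(z_*)\in\Omega$.

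We claim that, for a large integer $m$, there is a path in $\Omega$ from $F(z_*)$ to $z_*-(0,m)$ along which $h$ strictly decreases. Enlarge the rectangles of $Z_0$ slightly and $\Z^2$-equivariantly, keeping them disjoint from each other and from $z_*$ and $F(z_*)$. They have finitely many shapes. For large $m$, the straight segment from $F(z_*)$ to $z_*-(0,m)$ is therefore too steep to meet both of the sides $x=\text{constant}$ of any one of them. Each passage through an enlarged rectangle can thus be replaced with a path in its boundary on which $h$ does not increase. A small perturbation of the resulting path proves the claim.

Choose points $z_0=F(z_*),z_1,\dots,z_l=z_*-(0,m)$ in order along this path, so close together that each segment $[z_{i-1},z_i]$ lies in $\Omega$. Let $\phi_i\ge0$ be a smooth $\Z^2$-periodic function which is supported in $\Omega$ and equals $1$ on that segment. Let $H_i$ be the time-one map of the vector field $\phi_i\cdot(z_i-z_{i-1})$. It fixes $Z_0$ pointwise, sends $z_{i-1}$ to $z_i$, and strictly decreases $h$ at every point which it moves. Put
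\[
G=H_l\circ\dots\circ H_1\circ F.
\]

The orbit segments from Theorem~\ref{thm:ode}\,b) are also orbit segments of $G$, so $S\subset\rho(G)$. Since $G(z_*)=z_*-(0,m)$, the rational point $(0,-m)$ belongs to $\rho(G)$. It is not on $L$, so $\rho(G)$ has interior.

For every $z$ we have $h(G(z)-z)\le\beta$, with equality only if $G(z)=F(z)$. Hence $L$ supports $\rho(G)$. By (R1), each point of $\rho(G)\cap L$ is the mean displacement of an invariant measure, and $G=F$ almost everywhere for this measure. The measure is then also invariant under the map lifted by $F$, so the point lies in $\rho(F)=S$.

Suppose that there is a supporting line at $v+w$ other than $L$. Then some linear form $\ell$ with $\ell(w)>0$ attains its maximum over $\rho(G)$ at $v+w$. By (R4), $\ell(G^N(z)-z)-N\ell(v+w)$ is bounded above. But along the orbit segments from Theorem~\ref{thm:ode}\,b) with the positive sign, \eqref{eq:disp} shows that this quantity equals
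\[
\big(x(t_0+N)-x(t_0)-N\big)\,\ell(w),
\]
which tends to infinity. So $L$ is the only supporting line at $v+w$.

An isolated extreme point of a planar convex body is a corner between two edges, and has more than one supporting line. The extreme point $v+w$ is therefore not isolated. The same argument applies to $v-w$.
\end{proof}

\section{Segments which are not realised}
\label{sec:obstruction}

Part~a) of Theorem~\ref{thm:obstruction} follows by compactness from the obstruction (R3) of Le Calvez and Tal. Part~b) is a quantitative form of Herman's argument~\cite{He} for the uniqueness of the fibred rotation number.

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
a) Fix rationals $a<b$ and an integer $\Lambda$. Let $X$ be the set of $(\alpha,\beta)$ for which some $\Lambda$-bi-Lipschitz lift has a rotation set with empty interior containing the part of $L(\alpha,\beta)$ above $[a,b]$. There are countably many choices of $a,b,\Lambda$, so it suffices to show that $X$ is closed and nowhere dense.

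Let $(\alpha_i,\beta_i)\in X$ converge to $(\alpha,\beta)$, with corresponding lifts $F_i$. The periodic functions $F_i-\mathrm{id}$ are uniformly Lipschitz, and by (R1) each has a mean in a fixed bounded set. After passing to a subsequence, $F_i$ therefore converges uniformly to a $\Lambda$-bi-Lipschitz lift $F$. By the first part of (R2), $\rho(F)$ contains the part of $L(\alpha,\beta)$ above $[a,b]$. By the second part, $\rho(F)$ has empty interior. Hence $X$ is closed.

By (R3), $X$ contains no line of irrational slope through a rational point with first coordinate in $(a,b)$. Such lines are dense, so $X$ is nowhere dense.

\medskip
b) Write $F(z)=z+(\tau(z),\alpha\tau(z)+\beta)$, and let $\Lambda\ge2$ be a Lipschitz constant for $F$ in the maximum norm of $\R^2$. Since $\beta$ is Diophantine, there is some $b$ such that, for every $T\ge1$, the continued fraction of $\beta$ has a denominator $N\in[\Lambda^T,\Lambda^{bT}]$.

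Fix an integer $M\ge1$. By hypothesis there are integers $p$ and $q\ge1$ such that, with $T=Mq$,
\[
\delta:=|q\alpha-p|\le\frac{\Lambda^{-(b+1)T}}{2+2\sup|\tau|}.
\]
Let $\Delta(z)$ be the first coordinate of $F^T(z)-z$. This function is $\Z^2$-periodic and $2\Lambda^T$-Lipschitz.

The map $F$ permutes the lines of slope $\alpha$ and preserves the order along them, so $s+\Delta(z+s(1,\alpha))$ increases with $s$. Also $|\Delta(z+q(1,\alpha))-\Delta(z)|\le1$, because $q(1,\alpha)$ is within $\delta$ of $(q,p)$. Consequently
\[
|\Delta(z+s(1,\alpha))-\Delta(z)|\le q+1\qquad\text{for }0\le s\le q.
\]
Put $y(z)=z_2-pz_1/q$ and $\Psi(y)=\Delta(0,y)$. Every $z$ has a translate by a multiple of $(q,p)$ which is within $\delta$ of $(0,y(z))+s(1,\alpha)$ for some $s\in[0,q]$. Hence
\[
|\Delta(z)-\Psi(y(z))|\le q+2\qquad\text{for all }z.
\]

Take $N$ as above. For $0\le i<N$ we have $|y(F^i(z))-y(z)-i\beta|\le N\delta\sup|\tau|$, so $\Psi(y(F^i(z)))$ is within $1$ of $\Psi(y(z)+i\beta)$. By the Denjoy--Koksma inequality, the average of the latter over $0\le i<N$ is within $\operatorname{Var}(\Psi)/N\le2$ of $\int_0^1\Psi$. Therefore
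\[
\Big|\frac1N\sum_{i=0}^{N-1}\Delta(F^i(z))-\int_0^1\Psi\Big|\le q+5\qquad\text{for all }z.
\]
Integrating against invariant measures and using (R1), we find that the first coordinates of any two points of $\rho(F)\subset L(\alpha,\beta)$ differ by at most $2(q+5)/T\le12/M$. Since $M$ is arbitrary, $\rho(F)$ is a point.
\end{proof}

\begin{remarks}\mbox{}
\begin{enumerate}[a)]
\item For shears, Theorem~\ref{thm:segments} becomes false if the exponent in~\eqref{eq:dio} is allowed to be any number $\kappa>1$. To see this, choose $\kappa'\in(1,\kappa)$ and an $\alpha$ whose continued fraction denominators satisfy $\log q_{i+1}\sim q_i^{\kappa'}$. By the Borel--Cantelli lemma, almost every $\beta$ is Diophantine and satisfies~\eqref{eq:dio} with this $\alpha$ and $\kappa$. Theorem~\ref{thm:obstruction}\,b) applies to all of these lines.
\item We have not found an exact arithmetic criterion for a segment to be the rotation set of a diffeomorphism: the explicit obstruction concerns only shears, and the general one gives no rate. Nor do we know whether the diffeomorphisms of Theorem~\ref{thm:segments} can be replaced with minimal, area-preserving or real-analytic ones.
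\end{enumerate}
\end{remarks}

\end{document}
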